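\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\tr}{\triangle}
\newcommand{\TF}{\mathrm{TF}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\title{The vortex lattice state for a rotating Bose-Einstein condensate: exact crystallization at strong coupling}
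\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two dimensional Gross-Pitaevskii energy of a rotating condensate when the vortex cores are small compared with the distance between vortices. We prove that, above a coupling constant which does not depend on the number of vortices, the triangular vortex lattice is the exact ground state of the homogeneous gas. No state with any period has a lower energy per unit area, and every periodic state with the same energy is a rigid copy of it. For a quadratic plus quartic trap we show that, throughout the fast rotation regime that precedes the giant vortex transition, the vortices of the bulk are singly quantized, uniformly separated and, apart from a vanishing fraction, locally arranged in a triangular lattice. The proofs take as an input the recently obtained optimality of the triangular lattice for Gaussian pair energies.
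\end{abstract}

\section{Introduction}

\subsection{Physical background}

A superfluid responds to rotation by nucleating quantized vortices. In a rapidly rotating Bose-Einstein condensate they are seen to form a very regular triangular lattice \cite{ARVK}, the pattern predicted long before for type II superconductors \cite{Abr,KRA} and for rotating helium \cite{Tk}. To derive this pattern from the minimization of the Gross-Pitaevskii energy is a central problem of the mathematical theory.

In a quadratic plus quartic trap the rotation speed can be increased without bound. One expects to meet in turn a vortex lattice, a vortex lattice around a central hole, and a giant vortex, that is an annulus free of vortices \cite{FJS}. Rougerie \cite{R} established the last phase in an extreme rotation regime. The order of magnitude of the speed at which it sets in was later found in \cite{CPRY,CD}, and below that speed the vorticity is known to be uniformly distributed in the bulk \cite{CY,CPRY}. These results do not see how the vortices are arranged, a question which is recorded as open in \cite{CD}. The closest results in this direction are the following.
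\begin{itemize}
\item Sandier and Serfaty \cite{SS} showed, for the Ginzburg-Landau model, that as the core size tends to zero the vortices minimize a Coulomb energy $W$ of point charges, up to an error $o(1)$ per vortex.
\item Recent work of OpenAI \cite{OAI1,OAI2} proves the planar case of the universal optimality conjecture of Cohn and Kumar \cite{CK}. By \cite{PS} the triangular lattice then minimizes $W$, see also \cite{OAI3}. Muratov and Simon \cite{MS} have announced a computer-assisted proof of uniqueness and stability for this point charge problem.
\item In the opposite limit of weak coupling, the minimal value of the lowest Landau level energy has been identified in \cite{DS,Ratio}.
\item Lattice solutions of the Ginzburg-Landau equations with widely separated cores were constructed in \cite{ST}, without any claim of global minimality.
\end{itemize}
The optimality statements in this list concern limit models, or hold up to an error proportional to the number of vortices. Such an error leaves room for a positive density of defects at any finite coupling. In this paper we show that at large finite coupling there are none.

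\subsection{Model}

In the units of \cite{R}, the energy of a condensate in a rotating quadratic plus quartic trap is
\begin{equation}\label{eq:F}
F_\om(u)=\int_{\R^2}|\nabla u-i\om x^\perp u|^2+V|u|^2+G|u|^4,\qquad V(x)=D_\Omega\frac{\om^2}{2}\left(|x|^2-1\right)^2,
\end{equation}
with $x^\perp=(-x_2,x_1)$. Here $\om$ measures the rotation, $G$ is the coupling constant and $D_\Omega\in(0,1)$. We write $u_\om$ for any minimizer under the constraint $\int|u|^2=1$. The regime of \cite{R} is $\om\gg G^2$, and the giant vortex transition takes place at $\om\propto G^2$. We shall be on the other side of it:
\begin{equation}\label{eq:regime}
\om\to+\infty,\qquad \ep_\om:=\left(\om/G^2\right)^{1/6}\to0,\qquad D_\Omega\to D_0\in(0,1].
\end{equation}
The distance between vortices is then of order $\ell_\om=(\pi/\om)^{1/2}$, and $\ep_\om$ is the order of the ratio of the core size to $\ell_\om$. On the scale $\ell_\om$ the gas is homogeneous, with energy
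\begin{equation}\label{eq:E}
E_\ep(u;\OO)=\int_\OO e_\ep(u),\qquad e_\ep(u)=\frac12|\nabla_Au|^2+\frac{(1-|u|^2)^2}{4\ep^2},
\end{equation}
where $\nabla_A=\nabla-iA$ and $A(x)=\pi x^\perp$. In these units there is one vortex per unit area.

This energy is invariant under multiplication by a constant phase, under rotations, and under the magnetic translations $T_yu(x)=e^{i\pi y^\perp\cdot x}u(x-y)$. Compositions of these maps will be called \emph{rigid motions}. Let $L\subset\R^2$ be a lattice whose fundamental cell has integer area $N$. We say that $u\in H^1_{\rm loc}(\R^2)$ is \emph{$L$-periodic} if, for each $y\in L$, $T_yu$ is a constant phase times $u$. Then $e_\ep(u)$ is a function on $\R^2/L$. The triangular lattice of density one is
\[
\Lambda=\Z a_0+\Z a_1,\qquad a_k=a\,e^{ik\pi/3},\qquad a^2=2/\sqrt3,
\]
and $P_\tr$ denotes its hexagonal Voronoi cell at the origin.

\subsection{Main results}

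We rely on the following statement, which is the case of Gaussians and periodic configurations in the main theorem of \cite{OAI1} and of \cite{OAI2}.

\begin{known}[Optimality of $\Lambda$ for Gaussian energies]\label{th:A}
Let $X\subset\R^2$ be invariant under $L$, with $N$ points in a fundamental cell of area $N$. For every $t>0$
\[
S_t(X):=\sum_{x\in X/L}\ \sum_{y\in X\setminus\{x\}}e^{-\pi t|x-y|^2}\ \geq\ N\Theta(t),\qquad \Theta(t):=\sum_{\xi\in\Lambda\setminus\{0\}}e^{-\pi t|\xi|^2}.
\]
\end{known}

Our main result is:

\begin{theorem}[Exact crystallization at strong coupling]\label{th:main}\mbox{}\\
There is an absolute constant $\ep_0>0$ such that the following holds for $0<\ep<\ep_0$.
\begin{enumerate}
\item Up to phases and magnetic translations, $E_\ep(\,\cdot\,;\R^2/\Lambda)$ has a unique minimizer $u_\tr$ among $\Lambda$-periodic functions. After a translation its zero set is $\Lambda$, and the zeros have degree one. Let $E^\tr_\ep$ be its energy.
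\item For every $N\geq1$, every lattice $L$ with cell area $N$ and every $L$-periodic $u$,
\begin{equation}\label{eq:main}
E_\ep(u;\R^2/L)\geq N E^\tr_\ep .
\end{equation}
Equality holds if and only if $u$ is the image of $u_\tr$ by a rigid motion.
\end{enumerate}
\end{theorem}

The essential point is that $\ep_0$ depends neither on $N$ nor on the shape of $L$. One can therefore pass to the thermodynamic limit at fixed coupling. One can also prescribe the mass.

\begin{corollary}[Thermodynamic limit and fixed density]\label{cor:main}\mbox{}
\begin{enumerate}
\item For $\ep<\ep_0$, the minimal energy per unit area on a square of side $R$, with free or Dirichlet boundary conditions, tends to $E^\tr_\ep$ as $R\to\infty$.
\item For every $g$ larger than an absolute constant there is $\ep<\ep_0$ with the following property. Among periodic functions $\psi$, of arbitrary period, such that $|\psi|^2$ has mean one, the mean of $|\nabla_A\psi|^2+g|\psi|^4$ is minimized exactly by the normalized rigid copies of $u_\tr$.
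\end{enumerate}
\end{corollary}

To treat the trap we need a measure of local order. For a point $x$ of a discrete set $X$, let $P_x$ be its Voronoi cell. The \emph{neighbors} of $x$ are the points whose cells share an edge with $P_x$. If there are exactly six, say $y_0,\dots,y_5$ in counterclockwise order, we set
\begin{equation}\label{eq:d}
d_x=\min\Big\{1,\ \min_{\vartheta\in\R}\max_k|y_k-x-e^{i\vartheta}a_k|\Big\},
\end{equation}
and otherwise $d_x=1$. Next, define $\mu^\TF$ by requiring that the Thomas-Fermi density $\rho^\TF=(\mu^\TF-V)_+/2G$ have integral one. For fixed $\delta\in(0,1)$ the \emph{bulk} is the disc or annulus
\[
\A_\delta=\{V\leq(1-\delta)\mu^\TF\}.
\]
We will see that it carries a fraction at least $1-C\delta-o(1)$ of the mass of $u_\om$.

\begin{theorem}[The vortex lattice state in the trap]\label{th:trap}\mbox{}\\
There are absolute constants $r_0,R_0>0$ such that, for fixed $\delta$, the following holds in the limit (\ref{eq:regime}).
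\begin{enumerate}
\item Eventually, every zero of $u_\om$ in $\A_\delta$ is nondegenerate, has degree one, and lies at distance at least $r_0\ell_\om$ from all other zeros. Every point of $\A_\delta$ is within $R_0\ell_\om$ of a zero.
\item Compute $d_x$ for the zero set of $u_\om$, with $\ell_\om$ as the unit of length. Then the average of $d_x^2$ over the zeros in $\A_\delta$ tends to $0$. So does the average over the zeros in any square of side $\ell_\om|\log\ep_\om|^3$ centered in $\A_\delta$, uniformly with respect to the center.
\end{enumerate}
\end{theorem}

Let us describe the proof of Theorem \ref{th:main}. It has three parts.

We first prove that the Coulomb energy of a point configuration exceeds that of $\Lambda$ by at least $c\sum_xd_x^2$. As in \cite{PS}, this energy is a superposition of Gaussian energies. Very steep Gaussians are treated by hand, with the hexagon bound of Fejes T\'oth \cite{FT} and a resummation of distant pairs in the spirit of Theil \cite{Th}. Theorem \ref{th:A} allows us to discard all the others.

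We then show that the zeros of a minimizer have degree one, are uniformly separated and leave no large holes, whatever their number. Let $H$ be the stream function of the current. Multiplying the minimizer by a vortex at $p$ and an antivortex at $q$ gives
\begin{equation}\label{eq:star}
|H(p)-H(q)|\leq\log\left(1+|p-q|/\ep\right)+C_0 .
\end{equation}
A single vortex of degree one already saturates this inequality, and Liouville's theorem shows that there is no room for a second one nearby. The argument is related to Lieb's proof of separation for point charges, see \cite{RNS}. It requires no local energy bound and no vortex ball construction.

Finally we compare the Gross-Pitaevskii and Coulomb energies in each Voronoi cell. An error $o(1)$ per cell would be useless here. We show that, apart from terms whose sum over the cells is exactly zero, the error is a small multiple of $d_x^2$. For this we divide the minimizer by a copy of $u_\tr$ adapted to the cell (quotients of solutions were used in \cite{M,LM,PR}), and use the nondegeneracy of the degree one vortex to see that the core does not contribute.

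\subsection{Discussion}

Theorem \ref{th:main} confirms the Abrikosov-Tkachenko picture for the full nonlinear functional at all sufficiently strong couplings. Theorem \ref{th:trap} complements the giant vortex results of \cite{R,CPRY,CD}. It covers both the disc-shaped and the annular condensate, as long as the annulus contains many rows of vortices.

Theorem \ref{th:A} is the only recent result that we use. At present it is available in preprint form, with a Lean formalization reported by its authors. Proposition \ref{pr:W} is close in content to the rigidity estimates announced in \cite{MS}, where Voronoi null Lagrangians also play a role. Our proof of it is different and does not use that work.

Some questions remain open. The constant $\ep_0$ comes from compactness arguments and is not explicit, and we say nothing about intermediate couplings. In the trap we obtain local order only: the orientation of the lattice is not shown to be the same throughout the bulk.

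The plan is as follows. Section 2 deals with point configurations and Section 3 with the uniform estimates on vortices. Theorem \ref{th:main} and Corollary \ref{cor:main} are proved in Section 4, and Theorem \ref{th:trap} in Section 5.

\section{The point vortex energies}

\textbf{Notation.} We write $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl j=\partial_1j_2-\partial_2j_1$, $B_r=B(0,r)$, and $\theta$ for the polar angle. On the boundary of a domain, $n$ is the outer normal and $\tau=n^\perp$. We often use $\curl(hj)=h\curl j+\nabla^\perp h\cdot j$. The constants $c,C>0$ never depend on $\ep$, $N$ or $L$. We write $f\asymp g$ for $cg\leq f\leq Cg$.

A set $X$ is a \emph{Delone set} with constants $r_0,R_0$ if its points are at least $r_0$ apart and every point of the plane is within $R_0$ of $X$. In this section constants may depend on $r_0,R_0$. A point $x$ is \emph{good} if $d_x\leq\delta_0$, where $\delta_0$ is a small absolute constant, and \emph{bad} otherwise. If $X$ is invariant under $L$ we set
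\[
\DD=\DD(X)=\sum_{x\in X/L}d_x^2 .
\]
There are at most $C\DD$ bad points modulo $L$.

\begin{proposition}[Stability for steep Gaussians]\label{pr:G}\mbox{}\\
There are $c,t_1>0$ such that every Delone set $X$ as in Theorem \ref{th:A} satisfies
\[
S_t(X)-N\Theta(t)\geq c\,e^{-\pi ta^2}\DD(X)\qquad\mbox{for }t\geq t_1 .
\]
\end{proposition}

\begin{proof}
Sums over $x$ are taken modulo $L$, so that $\sum_x(|P_x|-1)=0$.

\emph{Step 1. The area of a cell.} Let $x$ be good, let $q_k=|y_k-x|^2-a^2$, and let $\vartheta_k$ be the angles between consecutive neighbors. The area $|P_x|$ is a smooth function of $(q,\vartheta)$. For $q=0$ it equals $\frac{a^2}4\sum\tan(\vartheta_k/2)$, which has a nondegenerate minimum, equal to $1$, at $\vartheta_k=\pi/3$ under the constraint $\sum\vartheta_k=2\pi$. At that point each derivative in $q_k$ is $1/(6a^2)$, by symmetry and scaling. Hence
\begin{equation}\label{eq:area}
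c\,d_x^2-C\sum_kq_k^2\ \leq\ |P_x|-1-\frac1{6a^2}\sum_kq_k\ \leq\ Cd_x^2
\end{equation}
with absolute constants. Summing over $x$ gives
\begin{equation}\label{eq:sumq}
\sum_{x\ \rm good}\ \sum_kq_k=O(\DD).
\end{equation}

Call a point \emph{tight} if another point of $X$ lies within $a-\delta_1$ of it. We claim that, for a small $\delta_1>0$, every bad point $x$ either satisfies $|P_x|\geq1+\delta_1$ or lies within $2R_0+1$ of a tight point. By compactness it is enough to consider a configuration with mutual distances at least $a$ and $|P_x|\leq1$, and to show that $d_x=0$ and that no further bisector touches $P_x$. We recall the classical argument. An open disc of radius $r=a/\sqrt3$ contains at most two points, so the caps cut from $B(x,r)$ by the bisectors are disjoint. They subtend angles $\alpha_i\leq\pi/3$. Therefore
\[
|P_x|\geq\frac{r^2}2\Big(\sum_i\sin\alpha_i+2\pi-\sum_i\alpha_i\Big)\geq\pi r^2\,\frac{\sin(\pi/3)}{\pi/3}=1,
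\]
with equality only for six caps of angle $\pi/3$, that is for $d_x=0$. A further bisector touching $P_x$ would come from a point in the closed circumscribed disc of an equilateral triangle $x\,y_k\,y_{k+1}$. Such a point would be closer than $a$ to one of the three vertices. This proves the claim.

\emph{Step 2. Neighbors.} Let $g(z)=e^{-\pi t(|z|^2-a^2)}$ and
\[
\Phi_x=\sum_{y\ \text{neighbor of}\ x}g(y-x)-6+6\pi a^2t\,(|P_x|-1).
\]
The function $\psi(s)=e^{-s}-1+s$ is at least $c\min(s^2,|s|)$. At a good point $|q_k|\leq C\delta_0$, so $\psi(\pi tq_k)\geq c\,tq_k^2\min(t,1/\delta_0)$. If $\delta_0$ is small and $t$ is large, (\ref{eq:area}) thus gives
\[
\Phi_x\geq c\,t\,d_x^2+\frac12\sum_k\psi(\pi tq_k)\qquad\mbox{for good }x .
\]
A tight point, good or bad, has $\Phi_x\geq\frac14e^{ct}$ for large $t$. A bad point with $|P_x|\geq1+\delta_1$ has $\Phi_x\geq ct$. The other bad points have $\Phi_x\geq-Ct$, and their number is at most $C$ times that of the tight points. For large $t$ we conclude that
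\begin{equation}\label{eq:near}
\sum_x\ \sum_{y\ \text{neighbor of}\ x}g(y-x)-6N=\sum_x\Phi_x\geq c\,t\,\DD .
\end{equation}

\emph{Step 3. Distant pairs.} Let $\FF$ be the set, modulo $L$, of ordered pairs $f=(x,y)$ with $x$ good and $y$ a neighbor of $x$, and let $q(f)=|y-x|^2-a^2$. If $y$ is good, set $f^s=(y,y')$ and $f^l=(y,y'')$, where $y'$ and $y''$ come three and four places after $x$ in the counterclockwise list of the neighbors of $y$. Thus $f^s$ continues $f$ nearly straight on, and $f^l$ turns left by nearly $\pi/3$. Both maps are injective where they are defined. Let $\alpha^s(f),\alpha^l(f)=O(d_y)$ be the deviations of the two turning angles from $0$ and $\pi/3$, taken to be zero if $y$ is bad. Each deviation sums to zero over the six pairs arriving at a good point with good neighbors. With (\ref{eq:sumq}) this shows that
\begin{equation}\label{eq:null}
\sum_\FF q=O(\DD),\qquad\sum_\FF\alpha^s=O(\DD),\qquad\sum_\FF\alpha^l=O(\DD).
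\end{equation}

Fix $\xi=ma_0+m'a_1$ with $m\geq1$, $m'\geq0$ and $k=m+m'\geq2$. Let $\Delta_k(x)=\max\{d_z:z\in X,\ |z-x|\leq2k\}$, so that $\sum_x\Delta_k(x)^2\leq Ck^2\DD$. Call $x$ \emph{$k$-regular} if $\Delta_k(x)\leq\delta_2k^{-2}$, with $\delta_2\leq\delta_0$ small. All but $Ck^6\DD$ points are $k$-regular.

Given $f\in\FF$ starting at a $k$-regular point $x$, define a path $f_1=f,f_2,\dots,f_k$ by $f_{i+1}=f_i^s$ for $i\neq m$ and $f_{m+1}=f_m^l$. Let $y(f,\xi)$ be its endpoint. If $f=(x,y_j)$ and $\vartheta$ is optimal in (\ref{eq:d}), then
\[
|y(f,\xi)-x-e^{i\vartheta}e^{ij\pi/3}\xi|\leq Ck^2\Delta_k(x)\leq1/10 .
\]
For fixed $x$, the points $y(f,\xi)$ are therefore distinct from one another, from $x$ and from the neighbors of $x$.

The number $|y(f,\xi)-x|^2$ is a function, determined by $\xi$, of the $q(f_i)$ and of the $k-1$ angle deviations along the path. It equals $|\xi|^2$ when they all vanish, and its first and second derivatives are $O(k^2)$. We expand it to first order, with remainder $O(k^4\Delta_k(x)^2)$, and sum over $f$. Each map $f\mapsto f_i$ is injective and misses at most $Ck^6\DD$ elements of $\FF$. Hence (\ref{eq:null}) gives
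\[
\sum_f\left(|y(f,\xi)-x|^2-|\xi|^2\right)=O(k^9\DD).
\]
Since $e^{-s}\geq1-s$, it follows that $\sum_fg(y(f,\xi)-x)\geq g(\xi)(6N-Ctk^9\DD)$. Now $6+6\sum_\xi g(\xi)=e^{\pi ta^2}\Theta(t)$, and $\sum_\xi k^9g(\xi)\to0$ as $t\to\infty$ because $|\xi|^2\geq3a^2$. Adding these inequalities to (\ref{eq:near}) completes the proof.
\end{proof}

Let $\OO$ be a polygonal domain or a torus and $Y\subset\OO$ a finite set. A vector field $j$ is \emph{compatible} with $Y$ if
\[
\curl j=2\pi\Big(\sum_{y\in Y}\delta_y-1\Big)\quad\mbox{in }\OO,
\]
$j-\nabla\theta(\cdot-y)$ is bounded near each $y\in Y$, and $j$ is bounded elsewhere. Its renormalized energy \cite{BBH,SS} is
\[
W(j;\OO)=\lim_{r\to0}\Big(\frac12\int_{\OO\setminus\bigcup B(y,r)}|j|^2+\pi\,\#Y\log r\Big).
\]
Let $h_0$ be a $\Lambda$-periodic solution of $-\Delta h_0=2\pi(\sum_\Lambda\delta_\xi-1)$, and set $j_\tr=-\nabla^\perp h_0$ and $W_\tr=W(j_\tr;P_\tr)$.

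\begin{proposition}[Stability for the renormalized energy]\label{pr:W}\mbox{}
\begin{enumerate}
\item If $X$ is as in Proposition \ref{pr:G} and $j$ is compatible with $X$ on $\R^2/L$, then
\[
W(j;\R^2/L)\geq NW_\tr+c\,\DD(X).
\]
\item Let $\Cc$ be a square of side $R$ and let $X$ satisfy the Delone conditions within distance $4R_0$ of $\Cc$. Let $Y=X\cap\Cc$ and $\OO=\bigcup_{y\in Y}P_y$. If $j$ is compatible with $Y$ in $\OO$ and $|j\cdot\tau|\leq M$ on $\partial\OO$, then, as $R\to\infty$ with $M$ fixed,
\[
\#Y=R^2+O(R),\qquad W(j;\OO)\geq\#Y\,W_\tr+c\sum_{y\in Y}d_y^2-o(R^2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the second case we extend $j$ by zero to $\R^2$. In both cases write $\curl j=2\pi\nu$ and let $n$ be the number of points. Let $\phi_t=2te^{-2\pi t|x|^2}$. With the convention $\hat j(k)=\int e^{-2\pi ik\cdot x}j$, we have $\hat\phi_t^{\,2}=e^{-\pi|k|^2/t}$ and $|\hat\nu|\leq|k||\hat j|$. By Plancherel's formula
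\begin{equation}\label{eq:heat}
\frac d{dt}\,\frac12\|\phi_t*j\|_{L^2}^2\geq\frac\pi{2t}I_t,\qquad I_t=\int\big(e^{-\pi t|\cdot|^2}*\nu\big)\,d\nu .
\end{equation}
The field $j_\tr$ is divergence free with mean zero. For it (\ref{eq:heat}) is an equality, $I_t$ equals $\iota(t):=1+\Theta(t)-1/t$, and $\phi_t*j_\tr\to0$ as $t\to0$.

Write $j$ as a bounded field plus translates of one fixed truncation of $\nabla\theta$. This shows that
\[
\tfrac12\|\phi_t*j\|_{L^2}^2=W(j)+n\kappa(t)+o(1)\qquad\mbox{as }t\to\infty,
\]
with a function $\kappa$ that does not depend on $j$. Integrating (\ref{eq:heat}) and subtracting $n$ times the identity for $j_\tr$, we find for every $t_0\geq0$
\begin{equation}\label{eq:Wlow}
W(j)-nW_\tr\geq\frac\pi2\int_{t_0}^\infty\big(I_t-n\iota(t)\big)\frac{dt}t-\frac{\pi n}2\int_0^{t_0}\iota(t)\frac{dt}t .
\end{equation}
On the torus $I_t-N\iota(t)=S_t(X)-N\Theta(t)$. We take $t_0=0$, use Theorem \ref{th:A} for $t<t_1$ and Proposition \ref{pr:G} for $t\geq t_1$, and obtain item 1.

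For item 2, $\nu$ is $\sum_Y\delta_y-\mathbf 1_\OO$ plus a measure with bounded density on $\partial\OO$. This boundary has length $O(R)$, meets each unit disc in a bounded number of segments and stays $r_0/2$ away from $Y$. Since $\nu$ has total mass zero, $n=|\OO|+O(R)=R^2+O(R)$. For $t\geq t_0>0$ we get
\[
I_t-n\iota(t)=\sum_{y\neq y'\in Y}e^{-\pi t|y-y'|^2}-n\Theta(t)+O_{t_0}(Rt^{-1/2}).
\]
Repeat $Y$ with period $R+1$ in the directions of the sides of $\Cc$, and dilate by $1+O(1/R)$ to reach density one. The result is a periodic Delone set $X'$, with constants depending only on $r_0,R_0$, and $\DD(X')\geq\sum_Yd_y^2-O(R)$. On a fixed interval $[t_0,t_2]$, with $t_2\geq2t_1$, the last double sum is $S_t(X')+O(R)$, and we argue as for item 1. For $t>t_2$ we bound that sum below by zero. Then (\ref{eq:Wlow}) gives
\[
W(j;\OO)-nW_\tr\geq c\sum_Yd_y^2-C_{t_0,t_2}R-\frac{\pi n}2\Big(\int_0^{t_0}\iota\,\frac{dt}t+\int_{t_2}^\infty\Theta\,\frac{dt}t\Big).
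\]
The last bracket tends to zero as $t_0\to0$ and $t_2\to\infty$.
\end{proof}

\section{Uniform estimates on the vortices}

Let $U=|U|e^{i\theta}$ be the radial vortex of degree one, which solves $-\Delta U=(1-|U|^2)U$ in $\R^2$. Its only zero is the origin and is nondegenerate, and $|\nabla U|^2+1-|U|^2\leq C|x|^{-2}$. The limit
\[
\gamma=\lim_{K\to\infty}\Big(\int_{B_K}\frac12|\nabla U|^2+\frac14(1-|U|^2)^2-\pi\log K\Big)
\]
exists. We need two classical theorems, which are also recalled in \cite[Section 2]{GPS}.

\begin{known}[Entire local minimizers \cite{M,Sa,Sh}]\label{th:B}
A map $\R^2\to\mathbb C$ that minimizes $\int\frac12|\nabla u|^2+\frac14(1-|u|^2)^2$ under compactly supported perturbations is either a constant of modulus one or, up to a translation and a phase, $U$ or $\bar U$.
\end{known}

\begin{known}[Nondegeneracy \cite{DFK}]\label{th:C}
The quadratic form
\[
\int_{\R^2}|\nabla w|^2-(1-|U|^2)|w|^2+2(\re\bar Uw)^2
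\]
is nonnegative on the space where each of its three terms is integrable. On this space it vanishes only on the real span of $\partial_1U$ and $\partial_2U$.
\end{known}

In view of Section 5 we allow a slowly varying background $b$. Define $e_{\ep,b}$ and $E_{\ep,b}$ by replacing $(1-|u|^2)^2$ with $(b-|u|^2)^2$ in (\ref{eq:E}). Let $u$ solve
\begin{equation}\label{eq:EL}
-\nabla_A^2u=\ep^{-2}(b-|u|^2)u
\end{equation}
in a disc. Its current $J=\im(\bar u\nabla_Au)$ is divergence free. We set
\[
\rho=|u|,\qquad J=\rho^2v=-\nabla^\perp H,\qquad X=\{u=0\}.
\]
Away from $X$ we have $\curl v=-2\pi$, and with $s=\sqrt b-\rho$
\begin{align}
\Delta H&=2\pi\rho^2+2\rho^{-1}\nabla\rho\cdot\nabla H,\label{eq:H}\\
-\Delta s+\ep^{-2}\rho(\sqrt b+\rho)\,s&=\rho|v|^2-\Delta\sqrt b.\label{eq:s}
\end{align}
Equation (\ref{eq:EL}) also gives $\frac12\Delta\rho^2=|\nabla_Au|^2-\ep^{-2}\rho^2(b-\rho^2)$. For any complex function $z$ this leads to the splitting of Lassoued and Mironescu \cite{LM}:
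\begin{equation}\label{eq:LM}
e_{\ep,b}(uz)-e_{\ep,b}(u)=\frac14\dv\big((|z|^2-1)\nabla\rho^2\big)+\frac{\rho^2}2|\nabla z|^2+J\cdot\im(\bar z\nabla z)+\frac{\rho^4(1-|z|^2)^2}{4\ep^2}.
\end{equation}

Let $R_\ep=|\log\ep|^3$. We say that $u$ is \emph{admissible} if, in $B_{4R_\ep}$,
\begin{enumerate}
\item[(a)] $u$ solves (\ref{eq:EL}), with $\|b-1\|_{C^2}\leq\ep^{2/5}$ and $|u|^2\leq1+2\ep^{2/5}$;
\item[(b)] $E_{\ep,b}(u;B)\leq E_{\ep,b}(\tilde u;B)+\ep$ whenever $B$ is a disc of radius $\ep|\log\ep|$, $\tilde u=u$ on $\partial B$ and $|\tilde u|\leq2$;
\item[(c)] inequality (\ref{eq:star}) holds for all $p,q$, with a fixed absolute constant $C_0$.
\end{enumerate}
By (a) and interior estimates, $|\nabla_Au|\leq C/\ep$, and hence $|\nabla H|\leq C/\ep$, at distance at least $1$ from the boundary. From now on $o(1)$ refers to $\ep\to0$ and is uniform over admissible functions.

Call a lattice $L$ \emph{round} if the diameter of $\R^2/L$ is at most the length $\lambda$ of the shortest nonzero vector of $L$. The lattice $\Lambda$ is round. Every lattice has a round sublattice, generated by two of its points close to $(M,0)$ and $(0,M)$ for a large $M$.

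\begin{lemma}[The dipole inequality]\label{le:dipole}\mbox{}\\
Let $L$ be round and $\ep$ small. Every minimizer of $E_\ep(\,\cdot\,;\R^2/L)$ among $L$-periodic functions is admissible with $b=1$, and its stream function is periodic.
\end{lemma}

\begin{proof}
Minimizers exist by the direct method, since the phases in the periodicity condition vary in a compact set. Property (a) follows from the maximum principle, and (b) holds because $\lambda\geq\pi^{-1/2}$. The functions $e^{ik\cdot x}u$ are $L$-periodic too. Differentiating their energy at $k=0$ shows that $J$ has mean zero, so $H$ is periodic.

In proving (\ref{eq:star}) we may thus assume that $p-q$ lies in the Voronoi cell of $L$ at the origin. By the gradient bound we may also assume $r=|p-q|\geq20\ep$. The segment $[p,q]$ is at distance at least $\lambda/2$ from its translates under $L$, so its $r/5$-neighborhood embeds in the torus. By rescaling one fixed model we obtain a unimodular function $z_0$, smooth off $\{p,q\}$ and equal to $1$ outside this neighborhood, which agrees up to constant phases with $e^{i\theta(x-p)}$ in $B(p,r/10)$ and with $e^{-i\theta(x-q)}$ in $B(q,r/10)$. Let
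\[
z=z_0\min\left(1,|x-p|/\ep,|x-q|/\ep\right).
\]
Then
\[
\frac12\int|\nabla z|^2\leq2\pi\log\frac r\ep+C,\qquad\curl\im(\bar z\nabla z)=\frac2{\ep^2}\left(\mathbf 1_{B(p,\ep)}-\mathbf 1_{B(q,\ep)}\right).
\]
Since $\int J\cdot\im(\bar z\nabla z)=\int H\curl\im(\bar z\nabla z)$ and $|\nabla H|\leq C/\ep$, integration of (\ref{eq:LM}) gives
\begin{equation}\label{eq:dip}
E_{\ep,b}(uz)-E_{\ep,b}(u)\leq2\pi\sup\rho^2\,\log\frac r\ep+2\pi\big(H(p)-H(q)\big)+C .
\end{equation}
The left-hand side is nonnegative, $\rho\leq1$, and $p,q$ can be exchanged.
\end{proof}

\begin{proposition}[Structure of the vortex set]\label{pr:reg}\mbox{}\\
There are absolute constants $r_0,R_0$ such that, for small $\ep$, every admissible $u$ has the following properties in $B_{3R_\ep}$.
\begin{enumerate}
\item The zeros are nondegenerate, have degree one and satisfy the Delone conditions with constants $r_0,R_0$.
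\item For $x\in X$ and fixed $K$, the function $(T_{-x}u)(\ep\,\cdot)$ is, up to a phase, within $o(1)$ of $U$ in $C^2(B_K)$.
\item With $D=\dist(\cdot,X)$,
\begin{equation}\label{eq:reg}
\rho\asymp\min(1,D/\ep),\qquad|v|\leq C/D,\qquad|s|+\ep|\nabla s|\leq C\ep^2/D^2 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We argue along sequences $\ep\to0$. During the proof, $D$ denotes the minimum of $1$, the distance to $X$ and the distance to the boundary of $B=B_{4R_\ep-1}$. In Steps 3 to 5 we reduce the radius of the disc under consideration a bounded number of times, each time by $R_\ep/10$.

\emph{Step 1. Cores.} By (a), (b) and elliptic estimates, for any points $x_\ep\in B$ a subsequence of $(T_{-x_\ep}u)(\ep\,\cdot)$ converges in $C^2_{\rm loc}$ to one of the maps of Theorem \ref{th:B}. Hence every zero $x$ is nondegenerate, with degree $n_x=\pm1$, and the distances between zeros are much larger than $\ep$. Moreover $\rho\geq c\min(1,D/\ep)$ and $|v|\leq C/\min(\ep,D)$, and $\ep|J(x_\ep)|\to0$ whenever $D(x_\ep)/\ep\to\infty$. We also have $\curl v=2\pi(\sum n_x\delta_x-1)$. Item 2 will follow once we know that $n_x=1$.

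Suppose that $r\geq\ep$, and that $D\geq\ep$ and $|J|\leq q/\ep$ in $B(x,r)$. The maximum principle for (\ref{eq:s}), followed by gradient estimates at scale $\ep$, gives
\begin{equation}\label{eq:mod}
|s|+\ep|\nabla s|\leq C\big(q^2+\ep^2+e^{-cr/\ep}\big)\qquad\mbox{in }B(x,r/2).
\end{equation}

\emph{Step 2. A first bound on the current.} We claim that
\[
M=\max_{\bar B}\,(D/\ep)^{2/3}\,\ep|J|
\]
is bounded. Suppose $M\to\infty$. Let the maximum be attained at $x$, and put $r=D(x)$ and $q=\ep|J(x)|$. As $q\leq C$ we have $r/\ep\to\infty$, so $q\to0$ by Step 1. Also $q\geq(\ep/r)^{2/3}\geq\ep^{2/3}$. In $B(x,r/2)$ we have $|J|\leq2q/\ep$. By (\ref{eq:mod}) and (\ref{eq:H}),
\[
|\nabla\rho|\leq Cq^2/\ep\quad\mbox{and}\quad|\Delta H|\leq Cq^3/\ep^2\qquad\mbox{in }B(x,r/4).
\]
Let $r'=\ep q^{-3/2}=rM^{-3/2}$. The gradient estimate for the Laplacian in $B(x,r')$, combined with (\ref{eq:star}), yields
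\[
\frac q\ep=|\nabla H(x)|\leq\frac C{r'}\log\frac{r'}\ep+Cr'\frac{q^3}{\ep^2}\leq C\frac{q^{3/2}}\ep\log\frac1q .
\]
This contradicts $q\to0$. So $|J|\leq C\ep^{-1/3}D^{-2/3}$. Using (\ref{eq:mod}) again, we find that where $D\geq\ep$
\begin{equation}\label{eq:first}
|s|+\ep|\nabla\rho|\leq C(\ep/D)^{4/3},\qquad|v-J|\leq C\big(\ep D^{-2}+\ep^{1/15}D^{-2/3}\big).
\end{equation}

\emph{Step 3. Blow-up around a vortex.} Let $x\in X$ and $\ep\ll\ell\leq1$, with $\ell\to\ell_\infty$. Assume that for some $c_1\in(0,1)$ and every fixed $K$ the zeros in $B(x,K\ell)$ are eventually $c_1\ell$ apart. Set
\[
\Psi_\ep(y)=n_x\big(H(x+\ell y)-H(x)\big)+\log(\ell/\ep).
\]
We claim that a subsequence converges in $L^1_{\rm loc}(\R^2)$ to a function $\Psi$ such that
\begin{equation}\label{eq:lim}
-\Delta\Psi=2\pi n_x\Big(\sum_yn_y\delta_y-\ell_\infty^2\Big),\qquad\Psi\geq-\log|\cdot|-C_0,
\end{equation}
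the sum running over the limits of the rescaled zeros.

Indeed, $-\Delta H=\curl v-\curl(v-J)$. By (\ref{eq:first}) and Step 1, the rescaled field $\ell(v-J)(x+\ell\,\cdot)$ has norm at most $C_K\big(\frac\ep\ell\log\frac\ell\ep+\ep^{1/15}\big)=o(1)$ in $L^1(B_{2K})$. So in $B_K$ the function $\Psi_\ep$ is the sum of a Newtonian potential, which converges in $L^1$ along a subsequence, and of a harmonic function. Let $m(r)$ be the mean of $H$ on $\partial B(x,r)$. For $\ep\leq r\leq c_1\ell/2$,
\[
-2\pi r\,m'(r)=\oint J\cdot\tau=2\pi(n_x-\pi r^2)-\oint(v-J)\cdot\tau .
\]
With (\ref{eq:first}) this gives $m(r)=H(x)-n_x\log(r/\ep)+O(1)$. Hence the mean of $\Psi_\ep$ on $B_{c_1/2}\setminus B_{c_1/4}$ is bounded, and the harmonic function is bounded at the origin. By (\ref{eq:star}), $\Psi_\ep(y)\geq-\log(|y|+\ep/\ell)-C_0$, so the negative part of the harmonic function is bounded in $L^1(B_K)$. By the mean value property the harmonic function is itself bounded in $L^1(B_K)$, and the claim follows.

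The lower bound in (\ref{eq:lim}) forces $n_y=n_x$ for all $y$. Therefore
\[
-\Delta\big(\Psi+\log|\cdot|\big)=2\pi\sum_{y\neq0}\delta_y-2\pi n_x\ell_\infty^2 .
\]
A superharmonic function on $\R^2$ that is bounded below is constant. We conclude:
\begin{equation}\label{eq:liou}
\mbox{if }n_x\ell_\infty^2\leq0,\mbox{ then }\ell_\infty=0\mbox{ and the origin is the only limit zero.}
\end{equation}

\emph{Step 4. Separation and degree.} Let $\ell(x)\gg\ep$ be the distance from $x\in X$ to the nearest other zero, and suppose $\ell(x)\to0$. Fix $K_\ep=\ell(x)^{-1/2}$. As long as $B(x,K_\ep\ell(x))$ contains a zero $x'$ with $\ell(x')<\ell(x)/2$, replace $x$ by $x'$. The process stops after a total displacement $o(1)$. Step 3 then applies with $\ell=\ell(x)$ and $c_1=1/2$. There is a limit zero on the unit circle, which contradicts (\ref{eq:liou}). So the zeros are $r_0$ apart for some $r_0\in(0,1)$. Step 3 now applies with $\ell=1$, and (\ref{eq:liou}) shows that $n_x=1$.

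From now on Step 3 applies at every scale $\ep\ll\ell\leq1$. By (\ref{eq:first}), the rescaled equation (\ref{eq:H}) has bounded coefficients away from the zeros, so the $L^1$ bound on $\Psi_\ep$ improves to a $C^1$ bound there. At scales comparable to $\ep$ we use $|\nabla H|\leq C/\ep$ instead. Thus, for fixed $K$, if $x$ is a zero nearest to $y$ and $\ep\leq|y-x|\leq K$,
\begin{equation}\label{eq:Hloc}
\Big|H(y)-H(x)+\log\frac{|y-x|}\ep\Big|+|y-x|\,|\nabla H(y)|\leq C_K .
\end{equation}

\emph{Step 5. Absence of holes.} Let $\dist(y,X)>r_0/3$. Maximize
\[
p\mapsto H(p)-\sqrt{1+|p-y|^2}
\]
over the set where $|p-y|\leq|\log\ep|^2$ and $\dist(p,X)\geq r_0/3$. By (\ref{eq:star}) the maximum is not on the outer circle. At an interior maximum we would have $|\nabla H|\leq1$ and $\Delta H\leq2$, whereas (\ref{eq:H}) and (\ref{eq:first}) would give $\Delta H=2\pi+o(1)$. So it is attained at a point $p$ with $|p-x|=r_0/3$ for some $x\in X$. Using (\ref{eq:Hloc}) and then (\ref{eq:star}),
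\[
H(y)+|x-y|\leq H(p)+C\leq H(x)-|\log\ep|+C\leq H(y)+\log(1+|x-y|)+C .
\]
Hence $|x-y|\leq R_0$ for an absolute constant $R_0$. Finally (\ref{eq:Hloc}) with $K=R_0$, Step 1 and (\ref{eq:mod}) give (\ref{eq:reg}).
\end{proof}

\section{Lower bound on the energy of a cell, proof of Theorem \ref{th:main}}

We fix a smooth function $\chi$, equal to $0$ on $B_1$ and to $1$ outside $B_2$, and write $\chi_\ep=\chi(\cdot/\ep)$.

\subsection{A first expansion}

\begin{lemma}[Energy of a cell up to $o(1)$]\label{le:rough}\mbox{}\\
Let $u$ be admissible and $x\in X\cap B_{2R_\ep}$. There is a field $j_x$ on $P_x$, compatible with $\{x\}$ and equal to $v$ outside $B(x,2\ep)$, such that
\[
E_{\ep,b}(u;P_x)=\pi|\log\ep|+\gamma+W(j_x;P_x)+o(1),\qquad W(j_x;P_x)\geq-C .
\]
\end{lemma}

\begin{proof}
After a rigid motion, $x=0$ and $u=\rho e^{i(\theta+\psi)}$, where $\psi(\ep\,\cdot)\to0$ in $C^1$ on compact subsets of $\R^2\setminus\{0\}$. Let $j_x=\nabla\theta-A+\nabla(\chi_\ep\psi)$. For fixed $K\geq2$ we have $W(j_x;B_{K\ep})=\pi\log(K\ep)+o(1)$, while $E_{\ep,b}(u;B_{K\ep})$ tends to the energy of $U$ in $B_K$. On the rest of $P_x$, (\ref{eq:reg}) gives
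\[
\big|e_{\ep,b}(u)-\tfrac12|v|^2\big|\leq C\big(\ep^2D^{-4}+\ep^{2/5}D^{-2}\big),
\]
and the right-hand side has integral $O(K^{-2})+o(1)$. We let $K\to\infty$. The lower bound on $W$ follows from the Cauchy-Schwarz inequality on the circles of radius $r<r_0/2$, along which $j_x$ has circulation $2\pi(1-\pi r^2)$.
\end{proof}

\subsection{Comparison of two solutions}

In the rest of this section $b=1$. Let $u_1,u_2$ be admissible and vanish at the origin. Let $P$ be a convex polygon with $B_{1/3}\subset P\subset B_1$, at distance at least $1/4$ from their other zeros. On $P\setminus\{0\}$ we can write
\[
z=u_1/u_2=|z|e^{i\varphi},\qquad\nabla\varphi=v_1-v_2,
\]
with a single-valued $\varphi$. We choose the constant phase of $u_1$ so that $\varphi$ has mean zero on $B_{2\ep}\setminus B_\ep$. By (\ref{eq:reg}), $|z|\asymp1$ and $|\nabla z|\leq C/|x|$. Set
\begin{equation}\label{eq:Q}
Q=\int_P\frac{\rho_2^2}2|\nabla z|^2+\frac{(\rho_1^2-\rho_2^2)^2}{4\ep^2}
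=\int_P\frac{\rho_2^2}2\big|\nabla|z|\big|^2+\frac{\rho_1^2}2|\nabla\varphi|^2+\frac{(\rho_1^2-\rho_2^2)^2}{4\ep^2}.
\end{equation}
The errors in the next lemma are relative ones. They remain negligible however small $Q$ is.

\begin{lemma}[The core does not contribute]\label{le:core}\mbox{}\\
Uniformly in $u_1,u_2$ and $P$,
\begin{gather}
E_\ep(u_1;P)-E_\ep(u_2;P)=(1+o(1))Q+\frac14\oint_{\partial P}(|z|^2-1)\partial_n\rho_2^2-\oint_{\partial P}H_2\,\partial_\tau\varphi,\label{eq:core1}\\
\frac12\int_P|\nabla(\chi_\ep\varphi)|^2\leq(1+o(1))Q.\label{eq:core2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that for each fixed $K\geq2$
\begin{equation}\label{eq:mK}
m:=\|(u_1-u_2)(\ep\,\cdot)\|_{C^1(\bar B_K)}\leq o(1)\,Q^{1/2}.
\end{equation}
Otherwise there is a sequence along which $m>0$ and $Q\leq Cm^2$. We work in the variable $y=x/\ep$. After multiplication by a common phase, $u_2\to U$. By the normalization of $\varphi$ we also have $u_1\to U$, and $\varphi\to0$ locally uniformly off the origin.

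On $\{|y|\geq1\}$ the moduli $\rho_1,\rho_2$ are bounded below. By (\ref{eq:Q}) and Poincar\'e's inequality, a subsequence of $(|z|-1)/m$ and $\varphi/m$ converges, weakly in $H^1$ of each annulus $\{1<|y|<K'\}$, to functions $\sigma$ and $\psi$ with
\begin{equation}\label{eq:fin}
\int_{|y|>1}|\nabla\sigma|^2+\sigma^2+|\nabla\psi|^2<\infty,\qquad\int_{1<|y|<2}\psi=0 .
\end{equation}
Consequently $w_\ep=(u_1-u_2)/m=u_2(z-1)/m$ is bounded in $L^2_{\rm loc}(\R^2)$. It solves
\[
-(\nabla-i\ep^2A)^2w_\ep=(1-|u_1|^2)w_\ep-\re\big((\bar u_1+\bar u_2)w_\ep\big)u_2 .
\]
So a subsequence converges in $C^1_{\rm loc}$ to a solution of
\begin{equation}\label{eq:lin}
-\Delta w=(1-|U|^2)w-2\re(\bar Uw)U,
\end{equation}
with $\|w\|_{C^1(\bar B_K)}=1$, $w(0)=0$, and $w=U(\sigma+i\psi)$ for $|y|>1$.

By (\ref{eq:lin}) the field $\im(\bar U\nabla w+\bar w\nabla U)$ is divergence free in $\R^2$. For $|y|>1$ it equals $|U|^2(\nabla\psi+2\sigma\nabla\theta)$. Its flux through circles vanishes, so the circular means of $\psi$ are constant, and they are zero by (\ref{eq:fin}). Poincar\'e's inequality on circles then gives $\int_{|y|>1}\psi^2/|y|^2<\infty$. Thus $w$ belongs to the space of Theorem \ref{th:C}, and $|w|/|y|$ is square integrable at infinity. Testing (\ref{eq:lin}) against $w$ times a cut-off at large distance shows that the quadratic form vanishes at $w$. Hence $w=\xi\cdot\nabla U$ for some $\xi\in\R^2$. Since $w(0)=0$ and the zero of $U$ is nondegenerate, $w=0$. This contradiction proves (\ref{eq:mK}).

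\emph{Step 2.} We integrate (\ref{eq:LM}), with $u=u_2$, over $P\setminus B_r$ and let $r\to0$. We use
\[
J_2\cdot\im(\bar z\nabla z)=-\curl(H_2\nabla\varphi)+(\rho_1^2-\rho_2^2)\,v_2\cdot\nabla\varphi .
\]
The boundary terms on $\partial B_r$ vanish in the limit, because $H_2$ is smooth and $\oint\partial_\tau\varphi=0$. To obtain (\ref{eq:core1}) it remains to estimate
\[
\Big|\int_P(\rho_1^2-\rho_2^2)\,v_2\cdot\nabla\varphi\Big|\leq CQ^{1/2}\Big(\int_P\frac{(\rho_1-\rho_2)^2}{|x|^2}\Big)^{1/2}.
\]
The region outside $B_{K\ep}$ contributes at most $CQ/K^2$ to the last integral. In $B_{K\ep}$ we have $|\rho_1-\rho_2|\leq m|x|/\ep$, so this disc contributes at most $\pi K^2m^2=o(1)Q$. As $K$ is arbitrary, (\ref{eq:core1}) follows.

For (\ref{eq:core2}), note that $\rho_1^2\geq1-C/K^2$ outside $B_{K\ep}$, while $|\varphi|+\ep|\nabla\varphi|\leq Cm$ on $B_{K\ep}\setminus B_\ep$.
\end{proof}

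\subsection{The lattice solution}

\begin{proposition}[Properties of $u_\tr$]\label{pr:lat}\mbox{}\\
For small $\ep$, item 1 of Theorem \ref{th:main} holds, and
\begin{equation}\label{eq:Etr}
E_\ep^\tr=\pi|\log\ep|+\gamma+W_\tr+o(1).
\end{equation}
Choose $u_\tr$ to vanish on $\Lambda$. Then $\rho_\tr$ and $H_\tr$ are invariant under all isometries of $\Lambda$, so that
\begin{equation}\label{eq:mirror}
\partial_n\rho_\tr=v_\tr\cdot\tau=j_\tr\cdot\tau=0\qquad\mbox{on }\partial P_\tr .
\end{equation}
With a suitable additive constant in $H_\tr$, we have $H_\tr\to h_0$, $v_\tr\to j_\tr$ and $(1-\rho_\tr)/\ep\to0$ in $C^k_{\rm loc}(\R^2\setminus\Lambda)$ for every $k$.
\end{proposition}

\begin{proof}
For a minimizer on a round torus of area $N$, Lemma \ref{le:dipole} and Proposition \ref{pr:reg} apply around every point. Since $v$ is periodic, $\curl v$ has integral zero, so there are exactly $N$ zeros. For $L=\Lambda$ we can therefore translate any minimizer so that $X=\Lambda$.

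Apply (\ref{eq:core1}) to two such minimizers, with $P=P_\tr$. The boundary terms cancel by periodicity. Hence $Q=0$ and $z$ is constant, which is the uniqueness statement. Rotation by $\pi/3$ and the map $u\mapsto\bar u(x_1,-x_2)$ preserve this class of minimizers, which gives the invariance of $\rho_\tr$ and $H_\tr$. The function $h_0$ has the same invariance. The sides of $P_\tr$ lie on mirror lines of $\Lambda$, whence (\ref{eq:mirror}).

Let $j_0$ be the field of Lemma \ref{le:rough}. The difference $j_0-j_\tr$ is bounded, periodic and curl free, hence orthogonal to $\nabla^\perp h_0$. Therefore
\[
E^\tr_\ep=\pi|\log\ep|+\gamma+W_\tr+\tfrac12\|j_0-j_\tr\|^2_{L^2(P_\tr)}+o(1).
\]
On the other hand, there is a unimodular $u_0$ on $\R^2\setminus\Lambda$ with $\im(\bar u_0\nabla_Au_0)=j_\tr$, and it is $\Lambda$-periodic. Multiply it by the periodic extension of $|U(x/\ep)|$ from $P_\tr$. By the computation in Lemma \ref{le:rough}, this trial function has energy $\pi|\log\ep|+\gamma+W_\tr+o(1)$. This proves (\ref{eq:Etr}), and also that $v_\tr\to j_\tr$ in $L^2_{\rm loc}(\R^2\setminus\Lambda)$.

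The higher order estimates follow as in \cite{BBH1}. Away from $\Lambda$, the functions $v_\tr$ and $s/\ep^2$ are bounded by (\ref{eq:reg}). Suppose they are bounded in $C^k_{\rm loc}$. Then (\ref{eq:s}) bounds $\rho_\tr$ in $C^{k+1,\alpha}_{\rm loc}$. The system $\dv(\rho_\tr^2v_\tr)=0$, $\curl v_\tr=-2\pi$ then bounds $v_\tr$ in $C^{k+1,\alpha}_{\rm loc}$. Finally the maximum principle for (\ref{eq:s}), differentiated $k+1$ times, bounds $s/\ep^2$ in $C^{k+1}_{\rm loc}$. The stated convergences follow.
\end{proof}

\subsection{A refined lower bound}

Let $u$ be a minimizer on a round torus of area $N$. Its zero set $X$ is a periodic Delone set of density one, with absolute constants. Fix $\eta\in(0,1/2)$ and define
\[
\beta=H_\tr-(1-\eta)h_0,\qquad
k=e_\ep(u_\tr)+\curl(H_\tr v_\tr)-(1-\eta)\Big(\frac12|j_\tr|^2+\curl(h_0j_\tr)\Big).
\]
These functions are invariant under the isometries of $\Lambda$. By Proposition \ref{pr:lat}, if $\ep$ is small depending on $\eta$, then
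\begin{equation}\label{eq:small}
\|\beta\|_{C^2}+\|k\|_{C^1}\leq C\eta\qquad\mbox{in a fixed neighborhood of }\partial P_\tr .
\end{equation}
Let $p=O(\eta)$ be the mean of $k$ on $\partial P_\tr$. When a side of $P_\tr$ is parametrized affinely by $t\in[0,1]$, $\beta$ becomes a function $\beta_0(t)=\beta_0(1-t)$ which is the same for all sides. Define $\beta^*$ on each edge of the Voronoi tessellation of $X$ to be $\beta_0$ in the affine parameter of that edge. It does not matter from which side the edge is seen, so
\begin{equation}\label{eq:cancel}
\sum_{x\in X/L}Z_x=0,\qquad\mbox{where}\quad Z_x=p\,(|P_x|-1)-\oint_{\partial P_x}\beta^*\,v\cdot\tau .
\end{equation}

If $x$ is good, a rigid motion brings $x$ to the origin and its neighbors to within $d_x$ of $a_0,\dots,a_5$. We let $Q_x$ be the quantity (\ref{eq:Q}) for $u_1=u$, $u_2=u_\tr$ and $P=P_x$ in this position. If $x$ is bad we let $Q_x=0$.

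\begin{proposition}[Refined lower bound on the energy of a cell]\label{pr:cell}\mbox{}\\
There is an absolute constant $C_1$ such that the following holds for $\ep$ small depending only on $\eta$. For each $x\in X$ there is a field $j_x$ on $P_x$, compatible with $\{x\}$, with $j_x\cdot\tau=v\cdot\tau$ on $\partial P_x$ and
\begin{equation}\label{eq:cell}
E_\ep(u;P_x)-E^\tr_\ep\geq(1-\eta)\big(W(j_x;P_x)-W_\tr\big)+Z_x-C_1\eta\,d_x^2+\frac\eta2Q_x .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Case 1: $x$ is bad.} Take $j_x$ from Lemma \ref{le:rough}. By that lemma and (\ref{eq:Etr}),
\[
E_\ep(u;P_x)-E^\tr_\ep=W(j_x;P_x)-W_\tr+o(1)\geq(1-\eta)\big(W(j_x;P_x)-W_\tr\big)-C\eta .
\]
By (\ref{eq:reg}) and (\ref{eq:small}), $|Z_x|\leq C\eta$. Since $d_x>\delta_0$, (\ref{eq:cell}) follows.

\emph{Case 2: $x$ is good.} We use the position described above and write $P,d,Q$ for $P_x,d_x,Q_x$. Line integrals are over $\partial P$. The vertices of $P$ are within $Cd$ of those of $P_\tr$. Comparing corresponding points of the two boundaries, we get from (\ref{eq:mirror}), Proposition \ref{pr:lat} and (\ref{eq:small}) that on $\partial P$
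\begin{equation}\label{eq:bd}
\begin{gathered}
|\partial_n\rho_\tr|+|(v_\tr-j_\tr)\cdot\tau|\leq o(1)\,d,\qquad|v_\tr\cdot\tau|\leq Cd,\\
|\beta-\beta^*|+|\partial_\tau(\beta-\beta^*)|\leq C\eta\,d .
\end{gathered}
\end{equation}
The trace inequality gives $\oint\big||z|^2-1\big|\leq CQ^{1/2}$. So (\ref{eq:core1}) yields
\begin{equation}\label{eq:Elow}
E_\ep(u;P)\geq E_\ep(u_\tr;P)-\oint H_\tr\,(v-v_\tr)\cdot\tau+(1-o(1))Q-o(1)d^2 .
\end{equation}

The fields $v_\tr$ and $j_\tr$ have the same curl, so $(v_\tr-j_\tr)\cdot\tau=\partial_\tau\zeta$ for a function $\zeta$ of mean zero on $\partial P$. By (\ref{eq:bd}), $\zeta$ extends to a function on $P$ that vanishes on $B_{1/4}$ and has Lipschitz constant $o(1)d$. We set
\[
j_x=j_\tr+\nabla(\chi_\ep\varphi+\zeta).
\]
This field is compatible with the origin, and $j_x\cdot\tau=v_\tr\cdot\tau+\partial_\tau\varphi=v\cdot\tau$ on $\partial P$. Expand $|j_x|^2$, integrate the cross term by parts and use (\ref{eq:core2}). This gives
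\begin{equation}\label{eq:Wup}
W(j_x;P)\leq W(j_\tr;P)-\oint h_0\,(v-j_\tr)\cdot\tau+(1+o(1))Q+o(1)d^2 .
\end{equation}
Subtracting $1-\eta$ times (\ref{eq:Wup}) from (\ref{eq:Elow}), we obtain
\begin{equation}\label{eq:diff}
E_\ep(u;P)-(1-\eta)W(j_x;P)\geq\Gamma(P)-\oint\beta\,v\cdot\tau+(\eta-o(1))Q-o(1)d^2,
\end{equation}
where
\[
\Gamma(P)=E_\ep(u_\tr;P)+\oint H_\tr v_\tr\cdot\tau-(1-\eta)\Big(W(j_\tr;P)+\oint h_0\,j_\tr\cdot\tau\Big)
\]
depends only on the polygon. It remains to evaluate the first two terms on the right of (\ref{eq:diff}).

By (\ref{eq:mirror}), $\Gamma(P_\tr)=E_\ep^\tr-(1-\eta)W_\tr$. By Stokes' formula and (\ref{eq:small}),
\[
\Gamma(P)-\Gamma(P_\tr)=\int_{P\setminus P_\tr}k-\int_{P_\tr\setminus P}k=\int_{\partial P_\tr}k\,\nu+O(\eta d^2),
\]
where $\nu=O(d)$ is the normal displacement of the lines carrying the sides. On each side $\nu$ is affine, while $k$ is even about the midpoint and has mean $p$. So $\int k\nu=p\int\nu$. Since $\int\nu=|P|-1+O(d^2)$, we find
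\begin{equation}\label{eq:Gamma}
\Gamma(P)=E_\ep^\tr-(1-\eta)W_\tr+p\,(|P|-1)+O(\eta d^2).
\end{equation}

By (\ref{eq:bd}), $\beta-\beta^*$ extends from $\partial P$ to a function $\tilde\beta$ on $P$ that vanishes on $B_{1/4}$ and has Lipschitz constant $C\eta d$. As $v=v_\tr+\nabla\varphi$,
\[
\Big|\oint(\beta-\beta^*)\,v\cdot\tau\Big|\leq C\eta d^2+\Big|\int_P\nabla^\perp\tilde\beta\cdot\nabla\varphi\Big|\leq C\eta d^2+C\eta\,d\,Q^{1/2}\leq C\eta d^2+\frac\eta4Q .
\]
Inserting this and (\ref{eq:Gamma}) in (\ref{eq:diff}) proves (\ref{eq:cell}).
\end{proof}

\subsection{Proofs of Theorem \ref{th:main} and Corollary \ref{cor:main}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Item 1 is contained in Proposition \ref{pr:lat}. An $L$-periodic function is periodic for every sublattice of $L$, with the same energy per unit area. So in item 2 we may assume that $L$ is round, and it is enough to treat minimizers.

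The fields $j_x$ of Proposition \ref{pr:cell}, chosen periodically in $x$, have matching tangential components across the Voronoi edges. Together they form a field compatible with $X$ on $\R^2/L$. We sum (\ref{eq:cell}) over $X/L$ and use (\ref{eq:cancel}) and Proposition \ref{pr:W}:
\[
E_\ep(u;\R^2/L)-NE_\ep^\tr\geq\Big(\frac c2-C_1\eta\Big)\DD(X)+\frac\eta2\sum_xQ_x .
\]
The constants $c$ and $C_1$ are absolute. We fix $\eta\leq c/(4C_1)$, and this determines $\ep_0$. Inequality (\ref{eq:main}) follows.

If equality holds, all the $d_x$ and $Q_x$ vanish. The Voronoi cells are then copies of $P_\tr$ centered at the points of $X$ and meeting edge to edge, so $X=\Lambda$ after a rigid motion. By item 1, the rigid motions that preserve $\Lambda$ change $u_\tr$ only by a phase. Hence $Q_x=0$ means that $u/u_\tr$ is constant on $P_x$. This quotient is continuous off $\Lambda$, so it is constant. Conversely, a rigid copy of $u_\tr$ has energy $E_\ep^\tr$ per unit area.
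\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For item 1, cutting off $u_\tr$ near the boundary gives the upper bound. A minimizer on the square has $|u|\leq1$ and energy $O(R^2)$, so cutting it off in a boundary layer of width one costs $O(R^{3/2})$. We extend the result by zero to a square of integer side at most $R+1$, then periodically, and apply (\ref{eq:main}).

For item 2, let $m(\ep)=\int_{P_\tr}|u_\tr|^2$. By compactness and uniqueness $m$ is continuous on $(0,\ep_0)$, and $m\to1$ as $\ep\to0$. So every large $g$ equals $m(\ep)/(2\ep^2)$ for some $\ep<\ep_0$. If $|\psi|^2$ has mean one, the mean of $e_\ep(\sqrt m\,\psi)$ is a constant plus $m/2$ times the mean of $|\nabla_A\psi|^2+g|\psi|^4$. Theorem \ref{th:main} applies.
\end{proof}

\section{The vortex lattice in the trap, proof of Theorem \ref{th:trap}}

In this section constants may depend on $\delta$ and $D_0$, except for $C_0$, $r_0$ and $R_0$. We write $\mu=\mu^\TF$ and $\ell=\ell_\om$. Integration in the variable $|x|^2$ gives
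\begin{equation}\label{eq:scales}
\mu\asymp(G\om)^{2/3}=\om\,\ep_\om^{-2},\qquad|\A_\delta|\asymp|\{V\leq2\mu\}|\asymp\mu^{1/2}/\om\asymp G/\mu .
\end{equation}
On $\{V\leq2\mu\}$ we have $\big||x|^2-1\big|\leq C\mu^{1/2}/\om$, and therefore
\begin{equation}\label{eq:slow}
\ell|\nabla V|+\ell^2|\nabla^2V|\leq C\mu\,(\ep_\om+\mu^{-1/4})\leq C\mu\,\ep_\om^{1/2}.
\end{equation}
The minimizer solves
\[
-(\nabla-i\om x^\perp)^2u_\om+Vu_\om+2G|u_\om|^2u_\om=\mu_\om u_\om,\qquad\mu_\om=F_\om(u_\om)+G\int|u_\om|^4,
\]
and the maximum principle gives $|u_\om|^2\leq\mu_\om/2G$, see \cite[Section 3]{R}.

\medskip

\emph{Step 1. The chemical potential.} Let $E^\TF=\mu-G\int(\rho^\TF)^2$. Dropping the kinetic energy and using $V-\mu\geq-2G\rho^\TF$, we get
\[
F_\om(u_\om)\geq E^\TF+G\big\||u_\om|^2-\rho^\TF\big\|_{L^2}^2 .
\]
For an upper bound we normalize the function $(\mu/2G)^{1/2}h(V/\mu)\,u_\tr(x/\ell)$. Here $u_\tr$ is taken with $\ep=\ep_\om$, and $h$ is a fixed smooth uniform approximation of $(1-t)_+^{1/2}$ on $[0,\infty)$ that vanishes for $t\geq1$. By (\ref{eq:scales}), (\ref{eq:slow}) and (\ref{eq:Etr}), its kinetic energy is $O(\om|\log\ep_\om|)=o(\mu)$. Since $\int_{P_\tr}(1-|u_\tr|^2)\to0$, the factor $u_\tr$ changes the mass by $o(1)$ and the other two terms of the energy by $o(\mu)$. Improving the approximation $h$, we obtain $F_\om(u_\om)\leq E^\TF+o(\mu)$. Hence
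\[
G\big\||u_\om|^2-\rho^\TF\big\|_{L^2}^2=o(\mu),\qquad\mu_\om=\mu\,(1+o(1)).
\]
In particular, by (\ref{eq:scales}), the mass of $u_\om$ in $\A_\delta$ is that of $\rho^\TF$ up to $o(1)$, as announced in Section 1.3.

\medskip

\emph{Step 2. Admissibility.} Fix $x_0\in\A_\delta$. All estimates below are uniform in $x_0$. Define
\[
\kappa^2=\frac{\mu_\om-V(x_0)}{2G},\qquad\ep^{-2}=\ell^2\big(\mu_\om-V(x_0)\big),\qquad b(y)=\frac{\mu_\om-V(x_0+\ell y)}{\mu_\om-V(x_0)},
\]
and define $u$ by $u_\om(x_0+\ell y)=\kappa\,e^{i\om\ell x_0^\perp\cdot y}u(y)$. Then $\ep\asymp\ep_\om$, $u$ solves (\ref{eq:EL}), and $|u|\leq C$. By (\ref{eq:slow}), $\|b-1\|_{C^2(B_{7R_\ep})}\leq\ep^{2/5}$. In this disc $(|u|^2-1-\ep^{2/5})_+$ is a bounded subsolution for $-\Delta+2\ep^{-2}$, so it is exponentially small in $B_{6R_\ep}$. Thus (a) holds, even in $B_{6R_\ep}$.

Next we remove the mass constraint. Let $\tilde u$ agree with $u$ outside $B_{6R_\ep}$, with $|\tilde u|\leq2$ inside, and let $M=\int\big||\tilde u|^2-|u|^2\big|$. We claim that
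\begin{equation}\label{eq:almost}
E_{\ep,b}(u;B_{6R_\ep})\leq E_{\ep,b}(\tilde u;B_{6R_\ep})+\ep^{-1}M^2 .
\end{equation}
Let $w$ be the function corresponding to $\tilde u$ in the original variables, and $m=\int|w|^2$. We have $|m-1|\leq\kappa^2\ell^2M$ and $\kappa^2\ell^2\asymp\mu^{-1/2}=o(\ep)$, so $m\to1$. Rearranging $F_\om(w/\sqrt m)\geq F_\om(u_\om)$ gives
\[
\big(F_\om(w)-\mu_\om m\big)-\big(F_\om(u_\om)-\mu_\om\big)\geq(m-1)\,G\int\Big(\frac{|w|^4}m-|u_\om|^4\Big)\geq-C\mu\,(\kappa^2\ell^2M)^2 .
\]
The left-hand side equals $2\kappa^2\big(E_{\ep,b}(\tilde u;B_{6R_\ep})-E_{\ep,b}(u;B_{6R_\ep})\big)$. Since $\mu\ell^2\asymp\ep^{-2}$, (\ref{eq:almost}) follows.

For the competitors in (b) we have $M\leq C\ep^2|\log\ep|^2$, so (b) holds. For the dipole of Lemma \ref{le:dipole} we have $M\leq C\ep^2$. Then (\ref{eq:almost}), (\ref{eq:dip}) and the bound $\rho^2\leq1+2\ep^{2/5}$ give (c) with an absolute constant. So $u$ is admissible, and item 1 of Theorem \ref{th:trap} follows from Proposition \ref{pr:reg}.

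\medskip

\emph{Step 3. A local upper bound.} By (\ref{eq:reg}), $u$ and $u_\tr$ have energy $O(|\log\ep|)$ in each unit disc of $B_{2R_\ep}$. We can therefore choose $R\in[R_\ep,R_\ep+1]$ so that the square $\Cc=[-R,R]^2$ satisfies
\[
\oint_{\partial\Cc}e_{\ep,b}(u)+e_\ep(u_\tr)\leq CR|\log\ep| .
\]
By the one dimensional Sobolev inequality, $|u|$ and $|u_\tr|$ are $1+o(1)$ on $\partial\Cc$. Hence $z=u/(\sqrt b\,u_\tr)$ satisfies
\begin{equation}\label{eq:zbd}
\oint_{\partial\Cc}|\partial_\tau z|^2+\ep^{-2}(1-|z|^2)^2\leq CR|\log\ep| .
\end{equation}

We extend $z$ to $\Cc$ as follows. Tile $\Cc$ by equal squares with side between $1$ and $2$, and put $z=1$ on the tiles that do not touch $\partial\Cc$. On an inner edge with an endpoint $y\in\partial\Cc$, interpolate the phase linearly from $\arg z(y)\in(-\pi,\pi]$ to $0$, and the modulus from $|z(y)|$ to $1$ over a length $\ep$. The integral in (\ref{eq:zbd}), taken along this edge, is at most $C+C(1-|z(y)|)^2/\ep$. By the same Sobolev inequality, the sum over these edges is again $O(R|\log\ep|)$. In each boundary tile, with center $y_0$, extend $z$ homogeneously of degree zero about $y_0$ and multiply it by $\min(1,|y-y_0|/\ep)$. This gives
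\[
\int_\Cc|\nabla z|^2+\ep^{-2}(1-|z|^2)^2\leq CR|\log\ep|^2=o(R^2).
\]

Let $\tilde u=\sqrt b\,u_\tr z$ in $\Cc$ and $\tilde u=u$ outside. The boundary tiles contribute $o(R^2)$ to its energy. On the other tiles $e_{\ep,b}(\tilde u)\leq(1+C\ep^{2/5})e_\ep(u_\tr)+C\ep^{2/5}$, and $E_\ep(u_\tr;\Cc)\leq|\Cc|E_\ep^\tr+CR|\log\ep|$. The potential terms in the energies of $u$ and $\tilde u$ give $M\leq C\ep|\log\ep|^7$. So (\ref{eq:almost}) yields
\begin{equation}\label{eq:up}
E_{\ep,b}(u;\Cc)\leq|\Cc|\,E_\ep^\tr+o(R^2).
\end{equation}

\medskip

\emph{Step 4. Conclusion.} Let $Y$ be the set of zeros of $u$ in $[-R+R_0,R-R_0]^2$. The union $\OO$ of their cells lies in $\Cc$. The fields of Lemma \ref{le:rough} form a field $j$ compatible with $Y$ in $\OO$, which equals $v$ near $\partial\OO$ and is bounded there. By that lemma, (\ref{eq:Etr}) and item 2 of Proposition \ref{pr:W},
\[
E_{\ep,b}(u;\Cc)\geq\#Y\big(E_\ep^\tr-W_\tr-o(1)\big)+W(j;\OO)\geq\#Y\,E_\ep^\tr+c\sum_{x\in Y}d_x^2-o(R^2).
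\]
Moreover $\#Y=|\Cc|+O(R)$, and $RE_\ep^\tr=o(R^2)$. Comparison with (\ref{eq:up}) gives
\[
\sum_{x\in Y}d_x^2=o(R^2).
\]
Any square of side $|\log\ep_\om|^3$ centered at the origin lies in $[-R+R_0,R-R_0]^2$ and contains at least $cR^2$ zeros. This proves the statement about squares in item 2.

Finally, cover $\A_\delta$ by such squares, centered in $\A_\delta$ and with bounded overlap. By (\ref{eq:slow}) they lie in $\{V\leq2\mu\}$, so the sum of $d_x^2$ over the zeros in $\A_\delta$ is $o(\ell^{-2}|\{V\leq2\mu\}|)$. By item 1 and (\ref{eq:slow}), $\A_\delta$ contains at least $c\,\ell^{-2}|\A_{(1+\delta)/2}|$ zeros. The two areas are comparable by (\ref{eq:scales}), which completes the proof. \qed

\end{document}
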